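\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\tfrac12}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Size and frequency of large oscillations of the argument of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{abstract}
Write $S(t)=\pi^{-1}\im\log\zeta(1/2+it)$. For $2/3\le\beta<1$ we prove, unconditionally, that
$$
\max_{T^\beta\le t\le T}\pm S(t)\ge\bigg(\frac{\sqrt{2(1-\beta)}}{\pi}+o(1)\bigg)\sqrt{\frac{\log T\log\log\log T}{\log\log T}},
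$$
and that every smaller constant is exceeded on a set of measure greater than $T^\beta$. Thus $\pi S(t)$ reaches, with both signs, the lower bound of de la Bret\`eche and Tenenbaum for $\log|\zeta(1/2+it)|$, including its constant. On the Riemann hypothesis we obtain the constant $\sqrt{2(1-\beta)}/4$ for all $0\le\beta<1$. This improves a theorem of Chirre and Mahatab, which assumes the Riemann hypothesis and has an unspecified constant.
\end{abstract}

\maketitle

\section{Introduction}

The irregularities in the vertical distribution of the zeros of $\zeta(s)$ are measured by its argument on the critical line. If $N(t)$ counts the non-trivial zeros with ordinate in $(0,t]$, those of ordinate $t$ having weight $\hh$, then the Riemann--von Mangoldt formula reads
$$
N(t)=\frac{t}{2\pi}\log\frac{t}{2\pi e}+\frac78+S(t)+O\Big(\frac1t\Big),\qquad S(t)=\frac1\pi\im\log\zeta\big(\hh+it\big).
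$$
Here the logarithm is continued horizontally from the half-plane $\re s>1$, and at a jump $S(t)$ is the mean of its one-sided limits. The function $S$ is odd, $S(t)\ll\log(2+|t|)$, and $N(t+1)-N(t)\ll\log(2+t)$ for $t\geq0$; see \cite[Chapter IX]{Tit}. On the Riemann hypothesis (RH), Carneiro, Chandee and Milinovich \cite{CCM} proved that $|S(t)|\le(\frac14+o(1))\log t/\log\log t$.

Our subject is the opposite problem of finding large values of either sign. Improving on Selberg \cite{Sel}, Tsang \cite{Ts} showed unconditionally that $S(t)=\Omega_\pm((\log t/\log\log t)^{1/3})$. On RH, Montgomery \cite{M} obtained the exponent $1/2$ in place of $1/3$. Put\footnote{We write $\log_2T=\log\log T$ and $\log_3T=\log\log\log T$.}
$$
M(T)=\sqrt{\frac{\log T\log_3T}{\log_2T}}.
$$
Also on RH, Bondarenko and Seip \cite{BS2} proved that $|S(t)|\gg M(T)$ for some $t\in[T^\beta,T]$. Chirre and Mahatab \cite[Theorem 1]{CM} then showed, under the same hypothesis, that for each $0<\beta<1$ there is a $c>0$ with
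\begin{equation}\label{eq:CM}
\max_{T^\beta\le t\le T}\pm S(t)\ge c\,M(T)
\end{equation}
for large $T$. Zhao \cite{Z} has recently extended \eqref{eq:CM} to all the iterated integrals of $S$. These papers do not specify $c$. Inoue, Kobayashi and Toma \cite{IKT} give explicit constants on RH for the increments of $S$, at sizes below $M(T)$. Farmer, Gonek and Hughes \cite{FGH} conjecture that the true maximal order of $S(t)$ is $\sqrt{\log t\log_2t}$.

More is known for the real part of the logarithm. Refining \cite{BS1, BS2}, de la Bret\`eche and Tenenbaum \cite{BT} proved that
\begin{equation}\label{eq:BT}
\max_{T^\beta\le t\le T}\log\big|\zeta\big(\hh+it\big)\big|\ge\big(\sqrt{2(1-\beta)}+o(1)\big)M(T),
\end{equation}
and their constant comes from an asymptotically optimal estimate for the logarithm of the G\'al sums on which the method rests. It is natural to ask whether $\pm\pi S(t)$ is as large as this, and how often. Dobner \cite{D} gave lower bounds for the measure of the set of $t\in[T,2T]$ with $\pm S(t)\ge V$, but they stop at $V\asymp(\log T/\log_2T)^{1/3}$, or at $V\asymp(\log T/\log_2T)^{1/2}$ on RH. We address both questions.

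\begin{theorem}\label{thm:main}
Let $2/3\le\beta<1$ and $0<c<\sqrt{2(1-\beta)}/\pi$ be fixed. Then, for each choice of sign and all sufficiently large $T$,
\begin{equation}\label{eq:meas}
\meas\big\{t\in[0,T]:\ \pm S(t)\ge c\,M(T)\big\}>T^\beta.
\end{equation}
In particular \eqref{eq:CM} holds, unconditionally, with this value of $c$.
\end{theorem}

\begin{theorem}\label{thm:RH}
Assume RH. Then \eqref{eq:meas}, and hence \eqref{eq:CM}, holds for all sufficiently large $T$ whenever $0\le\beta<1$ and $0<c<\sqrt{2(1-\beta)}/4$.
\end{theorem}

Theorem \ref{thm:main} says that for $0<c<\sqrt{2/3}/\pi$ the set in \eqref{eq:meas} has measure at least $T^{1-\pi^2c^2/2-o(1)}$. The case $\beta=2/3$ also gives \eqref{eq:CM} for every smaller $\beta$, and
$$
\limsup_{t\to\infty}\frac{\pm S(t)}{M(t)}\ge\frac1\pi\sqrt{\frac23}=0.2598\ldots.
$$
On RH, Theorem \ref{thm:RH} raises this to $\sqrt2/4=0.3535\ldots$. We do not improve the order of magnitude $M(T)$, and we have not been able to match \eqref{eq:BT} when $\beta<2/3$, even on RH.

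\subsection{Strategy outline}
We use the resonance method of Soundararajan \cite{So}, in the long form based on positivity that is due to Aistleitner \cite{A} and to Bondarenko and Seip \cite{BS1}. Our resonator has about $T^\kappa$ terms, with $\kappa$ just below $1-\beta$, and is built on primes of size $(\log T)^{1+o(1)}$. As in \cite{BT}, each prime may occur with either exponent $\pm1$. We choose its coefficients so that it is a sub-eigenvector for multiplication by the prime sum. This device comes from the spectral proofs of the linear programming bound for codes \cite{FT, BN, NS}. The resonator defines a probability measure $\nu$ with $\wh\nu\ge0$ and $\sum_p p^{-1/2}\,\wh\nu(\log p)\ge(\sqrt{2\kappa}+o(1))M(T)$.

To pass from the primes to $\pm S(t)$ we follow \cite{M, CM} and convolve with a kernel of constant sign. The kernel of \cite{CM} contains the factor $3\mp2\sin(u\log_2T)$, which transmits only a third of the resonance. To lose nothing, we replace this factor by a Fej\'er kernel of large degree. Its harmonics bring in primes of size $(\log T)^2,(\log T)^3,\dots$ with unfavourable phases, and positivity gives no upper bound for their contribution.

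We control the harmonics in two ways. First, $\wh\nu$ has small total mass. When $\kappa<1/3$, this forces the third and higher harmonics to be negligible (Lemma \ref{lem:primes}). Second, the even harmonics cancel between $t$ and $-t$, but to fix the sign of $S$ we must work with $t>0$ alone. We show that if \eqref{eq:meas} fails, then there is a height $U$ at which $\nu$ can be restricted to $[U,2U]$ with a negligible change in its Fourier coefficients. (Lamzouri \cite{La} handles a related problem of phases differently, with a Gamma density as weight.) For $\kappa\geq1/3$ we have to use a kernel with no higher odd harmonics, and this costs the factor $\pi/4$ in Theorem \ref{thm:RH}.

The small mass of $\wh\nu$ also yields a zero-density estimate with respect to $\nu$, which takes the place of RH in Theorem \ref{thm:main}. Ordinary density estimates were used for the same purpose in \cite{Sel, Ts, D} and, together with a long resonator to the right of the critical line, by Jaskari \cite{J}.

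\section{A convolution formula}

From now on $T$ is large, $p$ denotes a prime, $\varrho$ a non-trivial zero with ordinate $\gamma$, and
$$
L=\log T,\qquad \ell=\log_2T,\qquad h=\log_3T,\qquad M=M(T)=\sqrt{Lh/\ell}.
$$
Implied constants may depend on all fixed parameters. We write $\wh K(x)=\int_\R K(u)e^{-ixu}\dd u$, and use the same convention for measures. The following form of Selberg's formula is due to Tsang \cite[Lemma 5 and (2.14)]{Ts}; see also \cite[Lemma 3.3]{IKT}.

\begin{lemma}\label{lem:tsang}
Let $V(z)$ be analytic and $O((1+|z|)^{-2})$ in the strip $-3/2\le\im z\le0$. Then, for $t>0$,
\begin{align*}
\int_\R\log\zeta\big(\hh+i(t+u)\big)V(u)\dd u&=\sum_{n\ge2}\frac{\Lambda(n)\wh V(\log n)}{(\log n)\,n^{1/2+it}}\\
&\quad+2\pi\sum_{\re\varrho>1/2}\int_0^{\re\varrho-1/2}V(\gamma-t-i\alpha)\dd\alpha-2\pi\int_0^{1/2}V(-t-i\alpha)\dd\alpha.
\end{align*}
\end{lemma}

We call $K:\R\to\R$ \emph{admissible} if it is a Schwartz function and $\wh K$ has compact support. For such $K$ we put
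$$
F_K(t)=\sum_p\wh K\Big(\frac{\log p}{\ell}\Big)\frac1{p^{1/2+it}}.
$$

\begin{proposition}\label{prop:conv}
Fix an admissible $K$. Let $0<\eta\le1/\ell$ and $L\le t\le T$, and suppose that no zero satisfies both $\re\varrho\ge\hh+\eta$ and $|\gamma-t|\le L$. Then
$$
\pi\int_\R S(t+u)\,\ell K(\ell u)\dd u=\im F_K(t)+O\big(\eta^2\ell^2L+\ell\big).
$$
\end{proposition}

\begin{proof}
Let $\wh K$ be supported in $[-C,C]$. Then $K$ is entire, and both $K(z)$ and $K'(z)$ are $O(e^{C|\im z|}(1+|z|)^{-B})$ for every fixed $B$. We take imaginary parts in Lemma \ref{lem:tsang} with $V(z)=\ell K(\ell z)$. The primes give $\im F_K(t)$, and the higher prime powers give $O(\ell)$. For $0\le\alpha\le\hh$ we have $V(x-i\alpha)\ll\ell L^{C/2}(1+|x|)^{-B}$. With $B$ large, this shows that the last integral and the zeros with $|\gamma-t|>L$ contribute $O(1)$. For the other zeros we have $\alpha\le\eta$. Since $V$ is real on the real axis, $\im V(x-i\alpha)\ll\alpha\ell^2(1+|x|)^{-2}$ in this range. These zeros therefore contribute $\ll\eta^2\ell^2\sum_{\varrho}(1+|\gamma-t|)^{-2}\ll\eta^2\ell^2L$.
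\end{proof}

\section{The Resonator}\label{sec:res}

For finite sums $F(t)=\sum_\xi f(\xi)e^{i\xi t}$ and $G(t)=\sum_\xi g(\xi)e^{i\xi t}$ with real coefficients, we write $F\preceq G$ if $f(\xi)\le g(\xi)$ for all $\xi$. This relation is preserved under multiplication by any such sum with non-negative coefficients.

Fix $0<\kappa<1$ and $0<\eps<1/10$, and put $N=T^{\kappa+\eps}$. Let $I=\lfloor h^2-h^{3/2}\rfloor$ and $x_j=h^4(1+1/h)^j$ for $0\le j\le I$. Note that $x_I\le h^4e^{h-\sqrt h}=o(\ell)$. For $1\le j\le I$ define
$$
\mathcal P_j=\big\{p:\ Le^{x_{j-1}}<p\le Le^{x_j}\big\},\qquad V_j=\sum_{p\in\mathcal P_j}\frac1p,\qquad k_j=\Big\lfloor\frac{\kappa L}{Ix_j}\Big\rfloor,
$$
and let $\mathcal P$ be the union of the $\mathcal P_j$. By the prime number theorem, uniformly in $j$,
\begin{equation}\label{eq:Vj}
V_j=\log\frac{\ell+x_j}{\ell+x_{j-1}}+O(\ell^{-2})\sim\frac{x_j}{h\ell}.
\end{equation}
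We further set
$$
\sigma_j=\sqrt{2\big(V_j-e^{-h^4}\big)}\sim\sqrt{2V_j},\qquad a_j=\frac{\sqrt{k_j}}{\sigma_j},\qquad m_j=\big\lfloor\sqrt{k_j}\big\rfloor.
$$
Any set of at most $k_j$ primes from $\mathcal P_j$ has reciprocal sum at most $e^{-h^4}$. Hence
\begin{equation}\label{eq:sigma}
\sum_{p\in\mathcal P_j\setminus\mathcal A}\frac2p\ge\sigma_j^2\qquad\text{whenever }|\mathcal A|\le k_j.
\end{equation}
Let $y_p(t)=p^{-1/2}(p^{it}+p^{-it})$, let $E_{j,n}(t)$ be the $n$th elementary symmetric polynomial in the $y_p(t)$ with $p\in\mathcal P_j$, and write $X_j=E_{j,1}$. We define
$$
R_j(t)=\sum_{k_j-m_j<n<k_j}a_j^n\sin\Big(\frac{\pi(k_j-n)}{m_j}\Big)E_{j,n}(t),\qquad R(t)=\prod_{j=1}^I\frac{R_j(t)}{\sqrt{D_j}},
$$
where $D_j$ is the sum of the squares of the coefficients of $R_j$. The resonator $R$ is real and even, and its coefficients are non-negative. By unique factorization, their squares add up to $1$.

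\subsection{Estimates with the resonator}

\begin{lemma}\label{lem:R}
For large $T$ the following hold.
\begin{enumerate}[(i)]
\item $R(t)^2\le R(0)^2\le N$.
\item $\big(\sum_jX_j\big)R\succeq\lambda R$, where $\lambda=(2\sqrt{2\kappa}+o(1))M$.
\item There is a constant $C$ such that $\displaystyle\log R(t)^2\le\frac{CL}{M}\sum_{j=1}^I\frac{|X_j(t)|}{x_j}+\frac{CL}{h^3}$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The number of frequencies in $R_j$ is at most
$$
\sum_{n\le k_j}2^n\binom{|\mathcal P_j|}{n}\le\Big(\frac{2eLe^{x_j}}{k_j}\Big)^{k_j}=\exp\big((1+o(1))k_jx_j\big).
$$
So $R$ has at most $T^{\kappa+o(1)}$ frequencies, and the Cauchy--Schwarz inequality gives the claim.

(ii) We fix $j$ and drop it from the notation. Let $E_{n}^{(p)}$ denote $E_n$ with the variable $y_p$ omitted. Since $y_p^2\succeq2/p$, it follows from \eqref{eq:sigma} that for $1\le n\le k$
$$
XE_n=(n+1)E_{n+1}+\sum_py_p^2E_{n-1}^{(p)}\succeq(n+1)E_{n+1}+\sigma^2E_{n-1}.
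$$
Put $s_n=\sin(\pi(k-n)/m)$ for $k-m\le n\le k$, and $s_n=0$ otherwise. For $k-m<n<k$ we have
$$
na^{n-1}s_{n-1}+\sigma^2a^{n+1}s_{n+1}=a^n\sigma\sqrt k\,\Big(\frac nk\,s_{n-1}+s_{n+1}\Big)\ge2\sigma\sqrt k\,\Big(1-\frac mk\Big)\cos\Big(\frac\pi m\Big)a^ns_n.
$$
Therefore $X_jR_j\succeq\lambda_jR_j$, where by \eqref{eq:Vj}, uniformly in $j$,
$$
\lambda_j\sim2\sqrt{2V_jk_j}\sim2\sqrt{\frac{2\kappa L}{Ih\ell}}.
$$
We multiply by the other factors of $R$, sum over $j$, and recall that $I\sim h^2$.

(iii) Again we drop $j$. For real $y$ we have $|1+zy|^2\le\exp(2y\re z+|z|^2y^2)$. Cauchy's inequality for $\prod_p(1+zy_p)$ on the circle $|z|=a$ thus gives
$$
a^n|E_n|\le\exp\big(a|X|+2a^2V\big)\le\exp\big(a|X|+2k\big),
$$
and so $|R_j|\le\exp(a_j|X_j|+3k_j)$. By \eqref{eq:sigma}, the squares of the coefficients of $E_n$ add up to at least $\sigma^{2n}/n!$. Taking $n=k-\lfloor m/2\rfloor$, we get $D_j\ge s_n^2k^n/n!\ge\hh$. It remains to note that $a_j\ll L/(Mx_j)$ by \eqref{eq:Vj}, and that $\sum_jk_j\le L/h^3$ because $\sum_{j=1}^I1/x_j\le h^{-3}$.
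\end{proof}

Let $\Phi(t)=e^{-t^2/2}$, and write $R(t)^2=\sum_\xi r(\xi)e^{i\xi t}$. Then $r(\xi)\ge0$, $r(0)=1$ and $\sum_\xi r(\xi)\le N$. For
\begin{equation}\label{eq:U}
T^{1-2\eps}\le U\le T^{1-\eps}
\end{equation}
we define an even probability measure $\nu=\nu_U$ by
$$
\mathrm{d}\nu(t)=\frac{R(t)^2\,\Phi(t/U)}{\sqrt{2\pi}\,U\,W(U)}\dd t,\qquad W(U)=\sum_\xi r(\xi)\Phi(U\xi)\ge1.
$$
Its Fourier transform is
\begin{equation}\label{eq:nuhat}
\wh\nu(x)=\frac1{W(U)}\sum_\xi r(\xi)\,\Phi\big(U(x-\xi)\big)\ge0.
\end{equation}
We will use the resulting \emph{majorant principle} (compare \cite[Chapter 7]{Mten}): if the coefficients of $F$ are bounded in modulus by those of $G\succeq0$, then $|\int F\dd\nu|\le\int G\dd\nu$ and $\int|F|^2\dd\nu\le\int|G|^2\dd\nu$. All the estimates below are uniform in the range \eqref{eq:U}.

\begin{proposition}\label{prop:nu}
The measure $\nu$ has the following properties.
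\begin{enumerate}[(i)]
\item $\nu(\mathcal E)\le N\meas(\mathcal E)/U$ for measurable $\mathcal E$, and $\nu(\{|t|>UL\})\ll Ne^{-L^2/2}$.
\item $\displaystyle\sum_{p\in\mathcal P}\frac{\wh\nu(\log p)}{\sqrt p}\ge\big(\sqrt{2\kappa}+o(1)\big)M$.
\item $\displaystyle\sum_{\substack{(a,b)=1\\ ab\le Z}}\wh\nu\Big(\log\frac ab\Big)\ll N\Big(1+\frac ZU\Big)$ for $Z\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Lemma \ref{lem:R}(i). Lemma \ref{lem:R}(ii) gives $(\sum_jX_j)R^2\succeq\lambda R^2$. Integrating against $\Phi(t/U)$, whose Fourier transform is positive, we get $\int\sum_jX_j\dd\nu\ge\lambda$, which is (ii). If $a/b\ne a'/b'$ are two fractions counted in (iii), then the smaller of the distinct integers $ab'$ and $a'b$ is at most $Z$. So the numbers $\log(a/b)$ are at least $1/(2Z)$ apart, and $\sum_{a,b}\Phi(U(\log(a/b)-\xi))\ll1+Z/U$ for every $\xi$. Now (iii) follows from \eqref{eq:nuhat}.
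\end{proof}

\section{Large primes and zeros off the critical line}\label{sec:zeros}

This section is needed only for Theorem \ref{thm:main}. Throughout it we assume that
\begin{equation}\label{eq:third}
N\le U^{1/3-\delta},\qquad\text{where }0<\delta<1/100\text{ is fixed}.
\end{equation}
We write $\|\cdot\|_B$ for the norm of $L^B(\nu)$.

\begin{lemma}\label{lem:primes}
Fix $A\ge3$ and $B\ge1$. Uniformly for complex numbers $|c_p|\le1$, we have
$$
\bigg\|\sum_{L^{3-\delta}<p\le L^A}\frac{c_p}{p^{1/2+it}}\bigg\|_B\ll\sqrt{\frac L\ell}\qquad\text{and}\qquad\bigg\|\sum_{p\le L^A}\frac{c_p}{p^{1/2+it}}\bigg\|_B\ll L^{3/4-\delta/2}.
$$
\end{lemma}

\begin{proof}
Put $\theta=\delta/10$ and let $L\le Y\le L^A$. Consider the block of primes $Y<p\le Y^{1+\theta}$, whose reciprocal sum is at most $1$, and let $X=\sum y_p$ over this block. Let $k\asymp L/\ell$ be the largest even integer with $Y^{(1+\theta)k}\le U$. By the majorant principle, the sum of $c_pp^{-1/2-it}$ over the block has $L^B(\nu)$-norm at most $\|X\|_k$.

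We expand $X^k$ as a sum over sequences $(p_1^{\pm1},\dots,p_k^{\pm1})$. In each sequence, the primes with exponent $+1$ have product $ad$ and the others have product $bd$, where $(a,b)=1$. The corresponding term is $d^{-1}(ab)^{-1/2}(a/b)^{it}$. Let $n$ be the number of prime factors of $d$, counted with multiplicity, and put $n_0=\lceil\theta k\rceil$.

If $n<n_0$, then $Y^{(1-2\theta)k}\le ab\le U$. The fraction $a/b$ determines $n$, each triple $(a,b,d)$ arises from at most $k!$ sequences, and the sum of $1/d$ over the possible $d$ is at most $1$. By Proposition \ref{prop:nu}(iii), these terms contribute $O(Nk^kY^{-(1/2-\theta)k})$ to $\int X^k\dd\nu$.

If $n\ge n_0$, then the sequence contains $n_0$ disjoint pairs of mutually inverse entries. Their positions can be chosen in at most $k^{2n_0}/(2^{n_0}n_0!)$ ways, and summing over the values of a pair gives a factor at most $2$. So the sum of these terms is $\preceq(ek/\theta)^{n_0}X^{k-2n_0}$. By H\"older's inequality,
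$$
\|X\|_k^k\le O\big(Nk^kY^{-(1/2-\theta)k}\big)+(ek/\theta)^{n_0}\|X\|_k^{k-2n_0}.
$$
One of the two terms on the right is at least half of the left-hand side. Since $N^{1/k}\ll Y^{1/3-\delta+\theta/3}$ by \eqref{eq:third}, we conclude that
$$
\|X\|_k\ll\sqrt k+kN^{1/k}Y^{-1/2+\theta}\ll\sqrt{L/\ell}+LY^{-(1+5\delta)/6}.
$$
The last term is at most $L^{1/2-2\delta}$ if $Y\ge L^{3-\delta}$, and at most $L^{3/4-\delta}$ if $Y\ge L^{3/2-\delta}$. The primes in $(L^{3-\delta},L^A]$, and those in $(L^{3/2-\delta},L^A]$, are covered by $O(1)$ blocks. Finally, the primes up to $L^{3/2-\delta}$ contribute $O(L^{3/4-\delta/2})$ trivially.
\end{proof}

For the rest of this section, let $y=L^{2/\delta}$. We call a positive integer \emph{rough} if it has no prime factor $p\le y$, and we mark sums over rough integers with a star.

\begin{lemma}\label{lem:rough}
Uniformly for complex numbers $|c_n|\le1$, we have
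$$
\int_\R\bigg|\sideset{}{^*}\sum_{n\le U^{2/3}}\frac{c_n}{n^{1/2+it}}\bigg|^2\dd\nu(t)\ll\exp\big(L^{3/5}\big).
$$
\end{lemma}

\begin{proof}
Let $\Omega(n)$ count the prime factors of $n$ with multiplicity. For $1\le z\le L$ and rough $n$ we have $z^{\Omega(n)}\le n^{\delta/2}$. A dyadic decomposition, Proposition \ref{prop:nu}(iii) and \eqref{eq:third} therefore give
\begin{equation}\label{eq:top}
\sideset{}{^*}\sum_{\substack{(a,b)=1\\ U^{2/3}<ab\le U^{4/3}}}\frac{z^{\Omega(ab)}}{\sqrt{ab}}\,\wh\nu\Big(\log\frac ab\Big)\ll L\max_{U^{2/3}\le Z\le U^{4/3}}N\Big(1+\frac ZU\Big)Z^{(\delta-1)/2}\ll LU^{-\delta/3}.
\end{equation}
Consider the real-valued function $\mathcal D_z$ and its mean $G(z)\geq1$, defined by
$$
\mathcal D_z(t)=\sideset{}{^*}\sum_{\substack{(a,b)=1\\ ab\le U^{2/3}}}\frac{z^{\Omega(ab)}}{\sqrt{ab}}\Big(\frac ab\Big)^{it},\qquad G(z)=\int_\R\mathcal D_z\dd\nu.
$$
Suppose that $1\le z\le\sqrt L$. For $p>y$ we have $q:=z/\sqrt p\le\hh$, and for every $n\in\Z$
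$$
\sum_{n_1+n_2=n}q^{|n_1|+|n_2|}=q^{|n|}\Big(|n|+1+\frac{2q^2}{1-q^2}\Big)\le(2q)^{|n|}(1+3q^2).
$$
Since $\sum_{y<p\le U}1/p\le\ell$, the coefficient of $(a/b)^{it}$ in $\mathcal D_z^2$, with $a/b$ reduced, is at most $e^{3z^2\ell}(2z)^{\Omega(ab)}/\sqrt{ab}$. It vanishes unless $ab$ is rough and $ab\le U^{4/3}$. Hence, by \eqref{eq:top},
$$
G(z)^2\le\int_\R\mathcal D_z^2\dd\nu\le e^{3z^2\ell}\big(G(2z)+1\big)\le e^{4z^2\ell}G(2z).
$$
We apply this with $z=1,2,\dots,2^{n-1}$, where $\sqrt L/2<2^n\le\sqrt L$, and use the trivial bound $G(2^n)\le T^2$. This gives
$$
\log G(1)\le2^{n+1}\ell+2^{1-n}L\ll\ell\sqrt L.
$$
To finish, expand the square in the statement and extract the greatest common divisor of the two variables. By \eqref{eq:top}, the integral is $O(L(G(1)+1))$.
\end{proof}

We can now prove the density estimate. The zeros are detected by the classical method \cite[Chapter 12]{Mtop}, applied after the small primes have been removed from the Euler product.

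\begin{proposition}\label{prop:zeros}
Let $\eta=L^{-1/4-\delta/8}$, and let $\mathcal Z$ be the set of real $t$ for which some zero satisfies $\re\varrho\ge\hh+\eta$ and $|\gamma-t|\le L$. Then $\nu(\mathcal Z)\ll L^{-B}$ for every fixed $B$.
\end{proposition}

\begin{proof}
By symmetry and Proposition \ref{prop:nu}(i), it is enough to consider $U^{1/2}\le t\le UL$. With $\mu$ the M\"obius function, define
$$
P(s)=\prod_{p\le y}\Big(1-\frac1{p^s}\Big)^{-1},\qquad Q(s)=\sideset{}{^*}\sum_{n\le U^{1/2}}\frac{\mu(n)}{n^s},\qquad D(s)=\sideset{}{^*}\sum_{n\le U^{2/3}}\frac1{n^s}.
$$
For $\re s\ge\hh$ we have the trivial bound $|P(s)|^{\pm1}\le\exp(O(\sqrt y))$.

We first discard those $t$ for which $|\sum_{p\le y}p^{-1/2-i(t+v)}|>L^{3/4-\delta/4}$ for some $v\in y^{-1}\Z$ with $|v|\le3y$. There are $O(y^2)$ such $v$. By Lemma \ref{lem:primes} with a large exponent, and Markov's inequality, the discarded set has $\nu$-measure $O(L^{-B})$. The derivative of $\sum_{p\le y}p^{-s}$ is $O(y)$ for $\re s\ge\hh$, and this sum differs from $\log P(s)$ by $O(\ell)$. So every remaining $t$ satisfies
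\begin{equation}\label{eq:P}
|P(\sigma+i(t+v))|^{\pm1}\le\Delta:=\exp\big(2L^{3/4-\delta/4}\big)\qquad\Big(\frac12\le\sigma\le\frac12+\frac1y,\ \ |v|\le2y\Big).
\end{equation}

Suppose that such a $t$ lies in $\mathcal Z$, and let $\varrho=\hh+b+i\gamma$ be a corresponding zero. The Dirichlet series of $\zeta Q/P$ has first coefficient $1$. Its $n$th coefficient vanishes for $1<n\le U^{1/2}$, and is always bounded by the divisor function. Thus, with $Y=U^{1/4}$, the Mellin formula for $e^{-n/Y}$ gives
$$
\frac1{2\pi i}\int_{(2)}\frac{\zeta Q}{P}(\varrho+w)\,\Gamma(w)Y^w\dd w=1+o(1).
$$
We move the line to $\re w=-b$. There is no pole at $w=0$, since $\zeta(\varrho)=0$, and the residue at $w=1-\varrho$ is $O(Te^{-\gamma})$. On the new line $\Gamma(w)\ll\eta^{-1}e^{-|\im w|}$, so the range $|\im w|>y/2$ is negligible by the trivial bounds. Using \eqref{eq:P} in the remaining range, we obtain
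\begin{equation}\label{eq:detect}
1\ll\frac{\Delta}{\eta Y^{\eta}}\int_{-y}^y\big|(\zeta Q)\big(\hh+i(t+v)\big)\big|\dd v.
\end{equation}

Next let $s=\hh+i\tau$, where $\tau=t+v$ and $|v|\le y$. As in \cite[Theorem 5.3]{IK}, we integrate the completed zeta-function at $s+w$ against $e^{w^2}/w$, move the line from $\re w=2$ to $\re w=-2$, and apply the functional equation. Since $1-s=\bar s$, this gives
$$
|\zeta(s)|\ll1+\bigg|\int_{(2)}\zeta(s+w)\,G_s(w)\frac{\mathrm dw}{w}\bigg|,\qquad G_s(w)=\frac{\Gamma((s+w)/2)}{\pi^{w/2}\,\Gamma(s/2)}\,e^{w^2}.
$$
By Stirling's formula, $G_s(w)\ll\tau^{(\re w)/2}e^{-(\im w)^2/2}$ for $0\le\re w\le10$. We write $\zeta=PD+P\,(\zeta/P-D)$. In the integral of the second part we move to $\re w=10$, and get $O(\tau^5U^{-19/3})=O(1)$. In the integral of the first part we move to $\re w=1/y$, where the range $|\im w|>y$ is negligible. By \eqref{eq:P},
$$
\big|\zeta\big(\hh+i(t+v)\big)\big|\ll1+y\Delta\int_{-y}^y\big|D\big(\hh+\tfrac1y+i(t+v+v')\big)\big|\dd v'.
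$$
We insert this into \eqref{eq:detect} and integrate with respect to $\nu$ over the set of $t$ under consideration. The Cauchy--Schwarz inequality and Lemma \ref{lem:rough} bound the $\nu$-measure of this set by
$$
O\big(\eta^{-1}y^3\Delta^2\exp(L^{3/5})\,Y^{-\eta}\big).
$$
As $Y^{-\eta}\le\exp(-\tfrac15L^{3/4-\delta/8})$, this is $O(L^{-B})$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:RH}}

We prove both theorems together. Choose $0<\kappa<1-\beta$ and then an integer $J\ge3$ so that
\begin{equation}\label{eq:choice}
\pi c<\Big(1-\frac1J\Big)\chi\sqrt{2\kappa},
\end{equation}
where $\chi=1$ for Theorem \ref{thm:main} and $\chi=\pi/4$ for Theorem \ref{thm:RH}. Fix $0<\eps<1/10$ and $0<\delta<1/100$ with $\kappa+\beta+4\eps\le1$. In Theorem \ref{thm:main} we have $\kappa<1/3$, so we can also arrange that \eqref{eq:third} holds throughout \eqref{eq:U}. Then Proposition \ref{prop:zeros} is available. In Theorem \ref{thm:RH} its conclusion is trivial, because $\mathcal Z$ is empty.

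Fix a sign, let $\mathcal B$ be the set in \eqref{eq:meas}, and suppose that $\meas\mathcal B\le T^\beta$ for a sequence of $T$ tending to infinity. We work along this sequence. Let $\mathcal E$ be the set of real $t$ that satisfy at least one of the conditions
$$
|t|\notin[2L,T/2],\qquad t\in\mathcal Z,\qquad\meas\big(\mathcal B\cap[\,|t|-L,|t|+L\,]\big)>L^{-2}.
$$
The last condition defines a set of Lebesgue measure at most $4L^3T^\beta$, and $NT^\beta/U\le T^{-\eps}$. So Propositions \ref{prop:nu}(i) and \ref{prop:zeros} give
\begin{equation}\label{eq:E}
\nu_U(\mathcal E)\ll L^{-B}\qquad\text{for every fixed }B.
\end{equation}
Let $K\ge0$ be a fixed admissible function with $\wh K(0)=1$, and let $t>0$ lie outside $\mathcal E$. In the integral $\pm\int S(t+u)\ell K(\ell u)\dd u$, the points with $|u|>L$ or $t+u\in\mathcal B$ contribute $O(1)$, and the others contribute at most $cM$. Since $\eta^2\ell^2L=o(M)$, Proposition \ref{prop:conv} yields
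\begin{equation}\label{eq:star}
\pm\im F_K(t)\le(\pi c+o(1))M\qquad(t>0,\ t\notin\mathcal E).
\end{equation}
We fix an even admissible function $\omega\ge0$ such that $\wh\omega\ge0$, $\wh\omega(0)=1$, and $\wh\omega$ is supported in $[-\delta,\delta]$. For instance, one may normalize the square of the Fourier transform of a smooth even bump function supported in $[-\delta/2,\delta/2]$.

\smallskip

\noindent(i)\,\textbf{Analysis of the prime sums}. Fix $\alpha\ge\hh$, and apply \eqref{eq:star} to $K(u)=\omega(u)(1+\cos(\alpha u+\phi))$ with $\phi\in\{0,\pi/2,\pi,3\pi/2\}$. For $x\ge0$ we have $\wh K(x)=\wh\omega(x)+\hh e^{i\phi}\,\wh\omega(x-\alpha)$, and the first term contributes $O(L^\delta)$ to $F_K$. Hence
$$
\sum_p\wh\omega\Big(\frac{\log p}\ell-\alpha\Big)\frac1{p^{1/2+it}}\ll M
$$
for positive $t\notin\mathcal E$, and by conjugation for negative $t\notin\mathcal E$. On $\mathcal E$ this sum is at most a fixed power of $L$. By \eqref{eq:E}, its norm in $L^2(\nu_U)$ is $O(M)$. A finite sum of translates $\wh\omega(x-\alpha)$ with $\alpha\ge\hh$ is at least $1$ on $[\hh,J]$, and the primes up to $L^{1/2}$ contribute $O(L^{1/4})$. The majorant principle therefore gives
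\begin{equation}\label{eq:L2}
\int_\R\bigg|\sum_{p\le L^J}\frac{c_p}{p^{1/2+it}}\bigg|^2\dd\nu_U(t)\ll M^2,
\end{equation}
uniformly for $|c_p|\le1$ and for $U$ in the range \eqref{eq:U}.

\smallskip

\noindent(ii)\,\textbf{Analysis of $W(U)$}. The number $W(U)$ is the mean of $R^2$ with respect to a Gaussian probability measure. Jensen's inequality for $x\log x$ shows that $\log W(U)\le\int\log R^2\dd\nu_U$. By \eqref{eq:L2} we have $\int|X_j|\dd\nu_U\ll M$ for each $j$. So Lemma \ref{lem:R}(iii) gives
\begin{equation}\label{eq:W}
\log W(U)\ll L\sum_{j=1}^I\frac1{x_j}+\frac L{h^3}\ll\frac L{h^3}.
\end{equation}
Now consider
$$
H(U)=\sum_\xi r(\xi)\bigg(M\Phi(U\xi)+\sum_{p\le L^J}\frac{\Phi(U(\log p-\xi))}{\sqrt p}\bigg)=W(U)\bigg(M+\sum_{p\le L^J}\frac{\wh\nu_U(\log p)}{\sqrt p}\bigg).
$$
The first expression shows that $H$ is non-increasing. The second, with \eqref{eq:L2}, shows that $M\le H(U)\ll MW(U)$. By \eqref{eq:W}, the function $\log H$ decreases by $O(L/h^3)$ in total over the range \eqref{eq:U}. This range contains $\gg L/\log h$ disjoint intervals of the form $[U/h,Uh]$, and on one of them the decrease is $o(1)$. For the corresponding $U$, which we fix from now on,
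\begin{equation}\label{eq:stable}
H(U/h)-H(Uh)=o\big(MW(U)\big).
\end{equation}

\smallskip

\noindent(iii)\,\textbf{Restriction to $[U,2U]$}. Fix a smooth function $\psi\ge0$ supported in $[1,2]$ with $\int\psi=1$, and define
$$
\mathrm d\nu^+(t)=\frac{R(t)^2\,\psi(t/U)}{U\,W(U)}\dd t,\qquad\text{so that}\qquad\wh{\nu^+}(x)=\frac1{W(U)}\sum_\xi r(\xi)\,\wh\psi\big(U(x-\xi)\big).
$$
This measure is at most a constant multiple of $\nu=\nu_U$. For all real $x$ we have
\begin{equation}\label{eq:compare}
\big|\wh\psi(x)-\Phi(x)\big|\ll\big(\Phi(x/h)-\Phi(hx)\big)+\frac1{\sqrt h}\sum_{n\in\Z}\frac{\Phi(x-n)}{1+n^2}.
\end{equation}
Indeed, the left-hand side is $O(\min(|x|,|x|^{-3}))$ and the sum over $n$ is $\gg(1+x^2)^{-1}$. This settles the ranges $|x|\le h^{-1/2}$ and $|x|\ge h^{1/2}$, since the difference in parentheses is never negative. In between, that difference is at least $\hh$. From \eqref{eq:compare} and \eqref{eq:nuhat} we get
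\begin{align*}
M\big|\wh{\nu^+}(0)-1\big|&+\sum_{p\le L^J}\frac{|\wh{\nu^+}(\log p)-\wh\nu(\log p)|}{\sqrt p}\\
&\ll\frac{H(U/h)-H(Uh)}{W(U)}+\frac1{\sqrt h}\sum_{n\in\Z}\frac1{1+n^2}\bigg(M+\sum_{p\le L^J}\frac{\wh\nu(\log p-n/U)}{\sqrt p}\bigg).
\end{align*}
The last sum over $p$ equals $\int e^{int/U}\sum_{p\le L^J}p^{-1/2-it}\dd\nu(t)$, which is $O(M)$ by \eqref{eq:L2}. Together with \eqref{eq:stable}, this proves that
\begin{equation}\label{eq:plus}
\wh{\nu^+}(0)=1+o(1),\qquad\sum_{p\le L^J}\frac{|\wh{\nu^+}(\log p)-\wh\nu(\log p)|}{\sqrt p}=o(M).
\end{equation}

\smallskip

\noindent(iv)\,\textbf{Final analysis}. Let $q(u)=\sum_{|n|<J}q_ne^{inu}$ be a non-negative trigonometric polynomial with $q_0=1$. The function $K=\omega q$ is admissible, and $\wh K(x)=\sum_nq_n\,\wh\omega(x-n)$. We integrate \eqref{eq:star} against $\nu^+$, which is supported on positive $t$. The set $\mathcal E$ contributes $o(1)$ by \eqref{eq:E}. By \eqref{eq:plus} we may then replace $\wh{\nu^+}(\log p)$ by the \emph{real} number $\wh\nu(\log p)$. We arrive at
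\begin{equation}\label{eq:final}
\sum_{n=1}^{J-1}(\pm\im q_n)\,\Sigma_n\le(\pi c+o(1))M,\qquad\text{where}\quad\Sigma_n=\sum_p\wh\omega\Big(\frac{\log p}\ell-n\Big)\frac{\wh\nu(\log p)}{\sqrt p}.
\end{equation}
All the terms of $\Sigma_1$ are non-negative, and $\log p\sim\ell$ uniformly for $p\in\mathcal P$. So Proposition \ref{prop:nu}(ii) gives
$$
\Sigma_1\ge\big(\sqrt{2\kappa}+o(1)\big)M.
$$

For Theorem \ref{thm:main}, let $q$ be the Fej\'er kernel evaluated at $u\pm\pi/2$, that is, $q_n=(1-|n|/J)(\pm i)^n$. Then $\pm\im q_1=1-1/J$ and $\im q_2=0$. For $n\ge3$ the sum $\Sigma_n$ involves only primes $p>L^{3-\delta}$, so Lemma \ref{lem:primes} gives $\Sigma_n\ll\sqrt{L/\ell}=o(M)$.

For Theorem \ref{thm:RH}, let $q$ be the Fej\'er mean of degree $J-1$ of the non-negative function $\frac\pi2(|\sin u|\mp\sin u)$, whose mean value is $1$. Then $\pm\im q_1=\frac\pi4(1-1/J)$, and $\im q_n=0$ for all $n\ge2$.

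In both cases \eqref{eq:final} implies that $(1-1/J)\chi\sqrt{2\kappa}\le\pi c$, contrary to \eqref{eq:choice}. Therefore $\meas\mathcal B>T^\beta$ for all large $T$. In particular $\mathcal B$ is not contained in $[0,T^\beta]$, and \eqref{eq:CM} follows. \qed

\end{document}
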